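\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\bk}{\mathbf k}
\newcommand{\bF}{\mathbf F}
\newcommand{\bS}{\mathbf S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ad}{ad}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{If $(\Z/p)^r$ acts freely on $S^{n_1}\times\dots\times S^{n_k}$,\\
with $n_j$ odd and $p\nmid n_j+1$, then $r\le 9k/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
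\maketitle

\begin{abstract}
The rank of an elementary abelian $p$-group acting freely on a product of $k$ odd-dimensional spheres is shown to be at most $9k/2$, provided that no dimension is $-1$ modulo $p$. The bound does not depend on the prime, on the dimensions, or on the action on homology. This proves the rank conjecture for these spaces up to an absolute constant. The proof counts the zeros of a determinant built from the Steenrod operation $P^1$.
\end{abstract}

A finite group acting freely on a sphere contains no $\Z/p\times\Z/p$ (P.~A.~Smith \cite{Smith}) and has only central involutions (J.~Milnor \cite{Milnor}). G.~Lewis \cite{Lewis} proposed an extension of Milnor's condition to $S^n\times S^n$, and J.~F.~Davis \cite{Davis} refuted it with a free action of $S_3\times S_3$ on $S^3\times S^3$. The expected extension of Smith's condition is the \emph{rank conjecture}: if $(\Z/p)^r$ acts freely on $X\simeq S^{n_1}\times\dots\times S^{n_k}$, then $r\le k$ (see \cite{AD}).

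For $p=2$ the conjecture was recently proved by K.~VandeBogert \cite{V}. For odd $p$ it is known when the dimensions are equal \cite{Carlsson,AB}, when they are large compared with their differences \cite{OY}, and when $p>3\dim X$ \cite{Hanke}. The general bounds are much weaker. W.~Browder \cite{Browder} gives $r<2^k$ for homologically trivial actions, and work of VandeBogert and M.~Walker announced in \cite{V} gives $r\le k(p-1)/\log_2p$. The first is exponential in $k$ and the second grows with $p$. We prove the bound in the title, which is linear in $k$ and independent of $p$. We do not reach $r\le k$. Nor does our argument cover even spheres, or primes $p\ge 23$ dividing some $n_j+1$.

The idea can be seen on a single sphere $S^{2d-1}$. The Euler class $f$ of the action satisfies $P^1f=Af$, with $A$ a class of degree $2p-2$. Restriction to the cyclic subgroup generated by $g$ gives $(d-A(g))f(g)=0$. So $d-A$ is a polynomial of degree $p-1$ on $(\Z/p)^r$ that vanishes away from $0$. If $p\nmid d$ it does not vanish at $0$, and the Chevalley--Warning theorem gives $r\le1$. For $k$ spheres we replace $d-A$ by a determinant, as in Bott's residue formula \cite{Bott}. The difficulty is that $X$ need not fiber equivariantly over a sphere, so there are no Euler classes. In their place we use the obstructions to finding an associative augmentation of the cochain algebra.

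Until the final theorem, $p$ is odd and $E=(\Z/p)^r$ acts freely on a finite-dimensional complex $X\simeq\prod_{j=1}^k S^{n_j}$, trivially on $H^*(X;\Z)$, with $n_j=2d_j-1\ge3$. Put
\[
e=2p-2,\qquad \ell=r(p-1),\qquad C=\Z/p,\qquad \Gamma=C^\ell .
\]
Map $\Gamma$ to $E$ by sending its $\ell$ generators to a basis of $E$, each basis vector being used $p-1$ times. A \emph{vertex} $b\in\{0,1\}^\ell$ defines $\iota_b:C\to\Gamma$, $c\mapsto cb$. If $b\ne0$, then $C$ acts freely on $X$ through $\iota_b$. This form of the Chevalley--Warning argument goes back to J.~Olson \cite{Olson}.

We work with spectra graded by a \emph{weight}, which will bound degrees of polynomials in $b$. Write $\pi_{s,w}$ for homotopy in degree $s$ and weight $w$, and $M(n)[s]$ for $M$ with weights raised by $n$ and degrees raised by $s$. Call $M$ \emph{even} if $\pi_{s,w}M=0$ for all odd $s$. Increasingly filtered spectra are the graded modules over $\Sp[h]$, where $h$ has degree $0$ and weight $1$. For a spectrum $M$, let $WM$ be the filtered spectrum with $\tau_{\ge-w}M$ in weight $w$. The functor $W$ is lax symmetric monoidal. Mapping spectra, homotopy fixed points and Tate constructions are formed one weight at a time. We write $C^*X$ for $\Map(X_+,H\Z)$.

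Let $Y$ be a pointed space, $Z$ a space, and $\bk$ a filtered $\E_\infty$-ring. The functor
\[
\N^\ell\times\Z\ni(v,j)\longmapsto \Map\bigl((Y^{\operatorname{supp}v}\times Z)_+,\bk_j\bigr)
\]
on the product poset is lax symmetric monoidal. Its left Kan extension along $(v,j)\mapsto j+\sum v_s$ is therefore a filtered $\E_\infty$-ring $\bk\langle Y,Z\rangle$. By the stable splitting of a product,
\begin{equation}\label{split}
\bk\langle Y,Z\rangle\simeq\bigoplus_{S\subset\{1,\dots,\ell\}}\Map(Y^{\wedge S}\wedge Z_+,\bk)(|S|),
\end{equation}
and the ring map to $\bk^{Y^\ell\times Z}$ multiplies the $S$-th summand by $h^{|S|}$. Put $\bS=\Sp[h]\langle\{0,1\},*\rangle$. It is free over $\Sp[h]$, and $H\F_p\otimes\bS$ is the discrete graded ring
\[
R=\F_p[h,b_1,\dots,b_\ell]/(b_s^2-hb_s),
\]
with all generators in weight $1$. Let $\fc=(b_1,\dots,b_\ell)$ and $\fm=(h)+\fc$. Each vertex gives a ring map $\bS\to\Sp[h]$. Setting $h=1$ turns an element of $R$ of weight $w$ into a polynomial function of degree at most $w$ on the vertices.

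Let $\T=H\Z^{tC}$, so that $\pi_*\T=\F_p[t^{\pm1}]$ with $t$ in degree $-2$, and let $\K=\T\otimes\bS$. The map $\tau_{\le 2p-3}\Sp_{(p)}\to H\Z_{(p)}$ is a square-zero extension of $\E_\infty$-rings \cite[\S7.4.1]{Lurie}, with $k$-invariant a unit multiple of $P^1$. Hence there are two $\E_\infty$-maps
\[
\phi_0=(1,0),\ \phi_1=(1,P^1)\ :\ H\Z\longrightarrow\Lambda=H\Z\oplus H\F_p[e]
\]
to the trivial square-zero extension. The $\T$-module $H\F_p^{tC}$ is free on $1$ and a class of degree $-1$. Apply $W$ and the Tate construction to $\phi_i$, project onto the summand generated by $1$, and tensor over $\Sp[h]$ with $\bS$. This gives $\E_\infty$-maps
\[
\phi_0,\phi_1:\K\longrightarrow\K[\eps]=\K\oplus\K(-e)[e].
\]
Here $\phi_0$ is the inclusion, and $\phi_1(t)=t+\eps h^et^p$. We write $\phi_i^*$ for extension of scalars.

The first step puts the actions of all the cyclic subgroups of $E$ into one polynomial family.

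\begin{proposition}\label{family}
There is a graded $\E_\infty$-$\K$-algebra $\A$ with the following properties.
\begin{enumerate}
\item As a module, $\A$ has a finite filtration with quotients $H^n(X;\Z)\otimes\K(n)[-n]$.
\item Its base change to a vertex $b$ is $(WC^*X)^{tC}$, with $C$ acting through $\iota_b$.
\item There is an equivalence of algebras $\phi_1^*\A\simeq\phi_0^*\A$ that is the identity modulo $\eps$. At $b=0$ and $h=1$ it is the one given by $C^*X=H\Z\otimes\Sp^X$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\kappa=H\Z$ or $\Lambda$, put
\[
\bF_\kappa=(W\kappa)\langle BC,*\rangle,\qquad \mathcal N_\kappa=\bigl(W\Map(X_+,\kappa)\bigr)^{h\Gamma}.
\]
Then $\mathcal N_\kappa$ is an $\E_\infty$-algebra over $(W\kappa)^{B\Gamma}$, and hence over $\bF_\kappa$. Give $\bF_\kappa$-modules the $t$-structure whose connective part is generated by the modules $\bF_\kappa(n)[-n]$, $n\in\Z$, and write $\tau$ for the connective cover. The generators include the unit and are closed under tensor product, so $\tau$ is lax symmetric monoidal. A module $M$ is $(-j)$-truncated exactly when $\pi_{s,w}M=0$ for $s>-w-j$.

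Let $D_\kappa$ be the cofiber of $\bF_\kappa\to(W\kappa)^{B\Gamma}$. By \eqref{split} it is the sum of the spectra $\Map(BC^{\wedge S},W\kappa/h^{|S|})$. In weight $w$ the homotopy of $W\kappa/h^{|S|}$ lies in degrees at most $-w+|S|-1$, and $BC^{\wedge S}$ is $(|S|-1)$-connected. So $D_\kappa$ is $(-1)$-truncated. Moreover $H^{|S|}(BC^{\wedge S};\Z)=0$ for nonempty $S$, so $D_{H\Z}$ is $(-2)$-truncated. Thus $(WH\Z)^{B\Gamma}$ has connective cover $\bF_{H\Z}$, and its homotopy object in degree $-1$ vanishes.

The action on $H^*(X;\Z)$ is trivial, so the Postnikov filtration of $C^*X$ gives a finite filtration of $\mathcal N_{H\Z}$ with quotients $H^n(X;\Z)\otimes(WH\Z)^{B\Gamma}(n)[-n]$. The functor $\tau$ preserves any cofiber sequence whose first term has no homotopy object in degree $-1$. Hence the algebra $\A'=\tau\mathcal N_{H\Z}$ has a filtration with quotients $H^n(X;\Z)\otimes\bF_{H\Z}(n)[-n]$, compatible with the map to $\mathcal N_{H\Z}$.

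For $i=0,1$, the map $\phi_i$ induces a map of $\bF_\Lambda$-algebras $\phi_i^*\A'\to\mathcal N_\Lambda$. Its source is connective. Since $H^*(X;\Z)$ is free, its cofiber is filtered by copies of $D_\Lambda(n)[-n]$, and so is $(-1)$-truncated. Therefore
\begin{equation}\label{equiv}
\phi_1^*\A'\simeq\tau\mathcal N_\Lambda\simeq\phi_0^*\A'.
\end{equation}

Finally, the maps $\{0,1\}^S\times BC\to BC^S$ given by the $\iota_b$ commute with the projections. They induce $\E_\infty$-maps, natural in $\kappa$,
\[
\bF_\kappa\longrightarrow(W\kappa)\langle\{0,1\},BC\rangle=(W\kappa)^{BC}\otimes_{\Sp[h]}\bS\longrightarrow(W\kappa)^{tC}\otimes_{\Sp[h]}\bS .
\]
For $\kappa=H\Z$ the target is $\K$, and for $\kappa=\Lambda$ it maps to $\K[\eps]$. Let $\A=\A'\otimes_{\bF_{H\Z}}\K$. Then (1) is clear. Restriction along $\iota_b$ gives the map in (2), and it is an equivalence on each quotient of the filtration. Part (3) follows from \eqref{equiv}, which is an equivalence over $\mathcal N_\Lambda$.
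\end{proof}

We shall divide $\K$ by ideals of $R$ that are not generated by regular sequences. By \cite[Corollary IV.4.13]{NS} there is an equivalence of $\E_\infty$-rings $\T\simeq\mathrm{THH}(\F_p)^{tC}$. So the cyclotomic Frobenius gives an $\E_\infty$-map $H\F_p\to\T$, and $\K=\T\otimes_{\F_p}R$. For a graded $R$-module $U$ put $U_\T=\T\otimes_{\F_p}U$. If $\fa\subset R$ is a homogeneous ideal, then $(R/\fa)_\T$ is an even $\E_\infty$-$\K$-algebra with homotopy $(R/\fa)[t^{\pm1}]$. The next lemma makes $P^1$ act on all of these quotients.

\begin{lemma}\label{HM}
The functors $U\mapsto\phi_0^*U_\T$ and $U\mapsto\phi_1^*U_\T$, from graded $R$-module spectra to $\K[\eps]$-modules, are equivalent as monoidal functors. The equivalence can be chosen to be the identity modulo $\eps$.
\end{lemma}

\begin{proof}
The Hopkins--Mahowald theorem says that $H\F_p$ is the free $p$-complete $\E_2$-ring with a nullhomotopy of $p$ \cite[Theorem 5.1]{ACB}. The weight zero part of $\T[h][\eps]$ is $\T\oplus\T[e]$. So the $\E_2$-maps from $H\F_p$ to this ring that lift our map to $\T$ form a torsor under $\Omega^{\infty+1}(\T[e])$. This space is connected, because $\T$ is even. Hence the composites of $H\F_p\to\T$ with $\phi_0$ and $\phi_1$ are homotopic as $\E_2$-maps over $\T$. Tensoring with $\bS$ gives a homotopy between the two $\E_2$-maps $R\to\K[\eps]$, and this induces the required equivalence.
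\end{proof}

The second step extracts a piece of algebra from $\A$. For $\alpha\in\N^k$ put $|\alpha|=\sum\alpha_jn_j$. A homogeneous element of the algebra $B$ below may be an infinite sum, and tensor products are completed accordingly. An $R$-linear homogeneous map respects such sums, since the coefficients of their tails lie in high powers of $\fm$.

\begin{proposition}\label{obstruction}
There is a homogeneous ideal $\fa\subset\fc$ that does not vanish at any vertex $b\neq0$, and a graded associative $R/\fa$-algebra $B$, with the following properties. Write $N=\fa/\fa^2$.
\begin{enumerate}
\item There are $y_j\in B$ of weight $-n_j$ such that the ordered monomials $y^\alpha$ are a topological basis of $B$ over $R/\fa$. The ring $B/\fc B$ is commutative.
\item There is a homomorphism of graded $R$-algebras $\Delta:B\to B\otimes B$ with $\Delta y_j\equiv y_j\otimes1+1\otimes y_j$ modulo $\fm$.
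\item There is an $R$-linear derivation $\theta$ of $B$, raising weight by $e$, with $\theta y_j\equiv(d_j-1)h^ey_j$ modulo $\fc$.
\item There is an element $w=\sum w_\alpha y^\alpha\in B\otimes N$ of weight $0$ whose coefficients $w_\alpha$ generate $N$, and
\[
\Delta w=w\otimes1+1\otimes w,\qquad(\theta+h^e)w=0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Build $\A$ from $\K$ as an $\E_1$-algebra by attaching cells one weight at a time. At each stage the cofiber in its lowest weight is a module over the graded field $\T$, and we attach one cell for each element of a basis. Modulo $\fm$ the attaching maps are decomposable, for reasons of weight. So the cells, shifted up one degree, give a basis for the reduced bar construction of $\A\otimes_\K\T$. By Proposition \ref{family}(2), this algebra is a tensor product of the algebras $\T\oplus\T(n_j)[-n_j]$. Its bar construction is even, with one basis element of weight $|\alpha|$ for each $\alpha$. Thus $\A$ has one cell for each $\alpha\ne0$, and \emph{every cell has odd degree}. The same argument applies to $\A\otimes_\K\A$.

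It follows that an $\E_1$-$\K$-algebra map from $\A$, or from $\A\otimes_\K\A$, to an even algebra is unique up to homotopy if it exists. It also follows that there is a smallest homogeneous ideal $\fa$ for which there is such a map
\[
\xi:\A\longrightarrow Q=(R/\fa)_\T .
\]
Indeed, at each cell we must add to $\fa$ the image of the attaching class, divided by a power of $t$, and no choices are involved. A base point of $X$ shows that $\fa\subset\fc$. If $\fa$ vanished at a vertex $b\ne0$, then $\xi$ would give a ring map $(C^*X)^{tC}\to\T$, with $C$ acting freely on $X$. This is impossible, since $X$ is finite-dimensional and so $(C^*X)^{tC}=0$.

For a finitely generated graded $R/\fa$-module $U$, regard $U_\T$ as an $\A$-bimodule through $\xi$, and let $\HH(U)$ be the spectrum of bimodule maps $\A\to U_\T$ over $\K$. As a bimodule, $\A$ has one even cell for each $\alpha\in\N^k$. So $\HH(U)$ is even, and
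\[
\pi_*\HH(U)=(B\otimes U)[t^{\pm1}],\qquad\text{where } B=\pi_0\HH(R/\fa).
\]
The module $B$ is topologically free over $R/\fa$, and it is a ring under the cup product. Modulo $\fc$, the algebra $\A$ is the tensor product of the algebras $\T\otimes_\Z WC^*S^{n_j}$. Hence $(B/\fc B)[t^{\pm1}]$ is a completed polynomial ring over $\F_p[h,t^{\pm1}]$ on the usual loop space classes $u_j$, of degree $n_j-1$ and weight $-n_j$. Let $y_j\in B$ be a lift of $t^{d_j-1}u_j$. Nakayama's lemma gives (1).

The extension $R/\fa^2\to R/\fa$ is classified by a map of $\E_\infty$-$R$-algebras $\eta:R/\fa\to R/\fa\oplus N[1]$. The composite $\eta\xi$ is a derivation $\A\to N_\T[1]$, and it determines a class
\[
tw\in\pi_{-2}\HH(N).
\]
As $N_\T$ is even, the class vanishes only if the derivation does. The same holds for every quotient of $N$. So if the coefficients of $w$ lie in $\fa'/\fa^2$, then $\xi$ lifts to $(R/\fa')_\T$, and $\fa'=\fa$. This shows that the coefficients generate $N$.

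The multiplication $\mu:\A\otimes_\K\A\to\A$ is a map of algebras. By uniqueness, $\xi\mu$ is homotopic to the product $\xi\cdot\xi$ formed in the commutative algebra $Q$. Restriction along $\mu$, together with such a homotopy, gives $\Delta$. Modulo $\fm$ it is the usual coproduct of the loop space homology, which proves (2). Since $\eta$ is an $\E_\infty$-map, the derivation attached to $\xi\cdot\xi$ is the sum of those attached to its two factors. Hence $\Delta w=w\otimes1+1\otimes w$.

By Proposition \ref{family}(3) and Lemma \ref{HM}, we may regard $\phi_1^*\xi$ as a map of $\E_1$-algebras $\A[\eps]\to Q[\eps]$ lifting $\xi$. Since $\eps Q$ is even, it is homotopic over $Q$ to $\phi_0^*\xi$. Fix such a homotopy. Extension of scalars along $\phi_1$ then gives a map
\[
1+\eps D:\pi_*\HH(U)\longrightarrow\pi_*\HH(U)[\eps],
\]
which is natural in $U$ and multiplicative for $U=R/\fa$. So $D$ is an $R$-linear derivation of $B[t^{\pm1}]$ with $Dt=h^et^p$, and it acts on $(B\otimes N)[t^{\pm1}]$ through the first factor. The class $tw$ depends only on $\xi$ and on $\eta$ as a map of $\E_1$-algebras. The equivalence of Lemma \ref{HM} is monoidal, so it carries $\phi_1^*\eta$ to $\phi_0^*\eta$. Therefore $D(tw)=0$. With $\theta=t^{1-p}D$, this reads $(\theta+h^e)w=0$, and (4) is proved.

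It remains to compute $\theta$ modulo $\fc$. Changing the chosen homotopy changes $D$ by an inner derivation, so it has no effect on the commutative ring $B/\fc B$. Setting $h=1$ is injective on each weight of this ring, and it takes $u_j$ to the Hurewicz image of $S^{n_j-1}\to\Omega X$. That class is defined over the sphere spectrum, so $Du_j=0$ by the last part of Proposition \ref{family}(3). Hence $\theta(t^{d_j-1}u_j)=(d_j-1)h^et^{d_j-1}u_j$, which is (3).
\end{proof}

The equation $(\theta+h^e)w=0$ is an infinite linear system. We now cut it down to a finite one in which only $2k$ columns are unrestricted. Call $\alpha$ \emph{low} if $y^\alpha$ is $y_j$ or $y_j^p$, and \emph{high} if $y^\alpha=y_j^{p^i}$ with $i\ge2$. Put $L=p^2-1$, and note that $L>e$.

\begin{lemma}\label{matrix}
There are a finite set $I$, consisting of all the low indices and some high ones, generators $f_\alpha$ of $\fa$ of weight $|\alpha|$ for $\alpha\in I$, and a matrix $T=(T_{\beta\alpha})_{\beta,\alpha\in I}$ over $R$, with the following properties.
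\begin{enumerate}
\item $Tf=0$, and $T_{\beta\alpha}$ is homogeneous of weight $e+|\beta|-|\alpha|$.
\item Modulo $\fc$ the matrix $T$ is diagonal. Its diagonal entry is $d_jh^e$ if $y^\alpha=y_j$, and $h^e$ otherwise.
\item If $\alpha$ is high, then $T_{\alpha\alpha}=h^e$, and $T_{\beta\alpha}\in\fm^L$ for $\beta\ne\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make an observation. Let $U$ be a finitely generated graded $R/\fa$-module, and let $v\in B\otimes U$ be homogeneous and primitive for $\Delta$. Then the submodule $U'$ generated by the coefficients of $v$ is generated by its low and high coefficients. To see this, reduce $v$ modulo $\fm U'$. The primitives of $\F_p[y_1,\dots,y_k]$ are spanned by the $y_j^{p^i}$, so the other coefficients lie in $\fm U'$, and Nakayama's lemma applies. In particular, $N$ is generated by the $w_\alpha$ with $\alpha$ in a finite set $I$ of the stated form. Let $f_\alpha\in\fa$ be homogeneous lifts of these. They generate $\fa$.

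Next let $y=y_j$, and let $q$ be a power of $p$. We claim that
\begin{equation}\label{powers}
\theta(y^q)\equiv0\pmod{\fm^{q-1}},\qquad
\Delta(y^q)\equiv y^q\otimes1+1\otimes y^q\pmod{\fm^{q}}.
\end{equation}
Both $B$ and $B\otimes B$ are commutative modulo $\fm$, so every inner derivation raises the $\fm$-adic order by at least one. The first congruence follows from the identity $\theta(y^q)=\ad(y)^{q-1}(\theta y)$. The second holds for $q=1$. Suppose that $\Delta(y^q)=u+c$, where $u=(y\otimes1+1\otimes y)^q$ and $c$ has order at least $q$. Then $\ad(u)=\ad(y\otimes1+1\otimes y)^q$ and $\ad(c)$ both raise order by at least $q$. By Jacobson's formula \cite[V.7]{Jacobson}, $(u+c)^p-u^p-c^p$ is a linear combination of terms obtained by applying $p-1$ of these operators to $c$. So $(u+c)^p-u^p$ has order at least $pq$, and the claim follows by induction.

Let $N_0\subset N$ be the submodule generated by the low $w_\alpha$. In $B\otimes N/(N_0+\fm^LN)$, the element
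\[
w-\sum_{\alpha\text{ high}}w_\alpha y^\alpha
\]
is primitive by \eqref{powers}, and its low and high coefficients are zero. By the observation it is zero. Thus
\begin{equation}\label{other}
w_\alpha\in N_0+\fm^LN\qquad\text{if $\alpha$ is neither low nor high.}
\end{equation}

Write $(\theta+h^e)y^\alpha=\sum_\beta c_{\beta\alpha}y^\beta$. For each $\beta\in I$ we have the relation $\sum_\alpha c_{\beta\alpha}w_\alpha=0$, and the sum is finite by weight. Modulo $\fc$,
\[
(\theta+h^e)y^\alpha\equiv\Bigl(1+\sum_j\alpha_j(d_j-1)\Bigr)h^ey^\alpha .
\]
If $\alpha$ is high, then $c_{\beta\alpha}\equiv h^e\delta_{\beta\alpha}$ modulo $\fm^L$, by \eqref{powers}. So the square matrix $(c_{\beta\alpha})_{\beta,\alpha\in I}$ satisfies (2) and (3) over $R/\fa$.

Now rewrite each $w_\alpha$ with $\alpha\notin I$ in terms of those with $\alpha\in I$, using \eqref{other} when $\alpha$ is not high. This changes the entries of the matrix by elements of $\fc$, and it changes the high columns by elements of $\fm^L$. Lift the resulting matrix to a homogeneous matrix $T$ over $R$ satisfying (2) and (3). Each entry of $Tf$ then lies in $\fa^2$, so it is a sum of terms $af_\alpha f_{\alpha'}$. Name the two indices so that $\alpha$ is low if either one is, and absorb the term by subtracting $af_{\alpha'}$ from the entry in column $\alpha$. This preserves (2), because $\fa\subset\fc$. It preserves (3) as well: if $\alpha$ is high, then so is $\alpha'$, and $f_{\alpha'}$ has weight at least $3p^2>L$. The diagonal entries are not affected by elements of $\fm^L$, since they have weight $e<L$.
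\end{proof}

We now drop the standing assumptions.

\begin{theorem}
Let $(\Z/p)^r$ act freely on a finite-dimensional CW-complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$, with every $n_j$ odd. If $p$ divides none of the numbers $n_j+1$, then
\[
r\le\frac{4p+5}{p-1}\,k .
\]
If either this condition holds or $p\le19$, then $r\le 9k/2$.
\end{theorem}

\begin{proof}
Suppose that $p$ divides no $n_j+1$. Then $p$ is odd and divides no $d_j$.

Assume first that every $n_j\ge3$ and that the action is homologically trivial. Take $T$ and $f$ from Lemma \ref{matrix}, set $h=1$, and regard $\delta=\det T$ as a function $\{0,1\}^\ell\to\F_p$. At a vertex $b\ne0$ the vector $f(b)$ is nonzero, by Proposition \ref{obstruction}, and $T(b)f(b)=0$. So $\delta(b)=0$. On the other hand, $\delta(0)=d_1\cdots d_k\ne0$. The multilinear polynomial representing $\delta$ is therefore $\delta(0)\prod_s(1-b_s)$, which has degree $\ell=r(p-1)$.

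To bound the degree from above, consider a nonzero term $\prod_\alpha T_{\sigma(\alpha)\alpha}$ of the determinant, and let $J$ be the set of high indices moved by the permutation $\sigma$. The high indices fixed by $\sigma$ contribute only powers of $h$. The other $2k+|J|$ indices are permuted among themselves, so the product of their entries has weight $e(2k+|J|)$. Each entry has weight at least $0$, and those in the columns of $J$ have weight at least $L$. Hence $L|J|\le e(2k+|J|)$, and the term has degree at most
\[
e(2k+|J|)\le 2ke\,\frac{L}{L-e}=4k(p+1).
\]
Comparing degrees gives
\begin{equation}\label{trivial}
r\le4k\,\frac{p+1}{p-1}.
\end{equation}

In the general case, let $H$ be the subgroup of $E=(\Z/p)^r$ that acts trivially on $H^*(X;\Z)$. Then $E/H$ acts faithfully on the $k$-dimensional space of indecomposables of $H^*(X;\Q)$. A faithful rational representation of $(\Z/p)^s$ has dimension at least $s(p-1)$, so $E/H$ has rank at most $k/(p-1)$. Suppose that $a$ of the spheres are circles. Then $\pi_1(X/H)$ is a central extension of $H$ by $\Z^a$, classified by an element of
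\[
H^2(H;\Z^a)=\operatorname{Hom}\bigl(H,(\Q/\Z)^a\bigr).
\]
The extension splits over the kernel $H'$ of this homomorphism, and $H/H'$ has rank at most $a$. So $H'$ acts freely on the universal cover $\widetilde X$, which is homotopy equivalent to the product of the other $k-a$ spheres. This action is homologically trivial, because $H^*(X;\Z)\to H^*(\widetilde X;\Z)$ is onto. By \eqref{trivial}, which is trivial if $a=k$,
\[
r\le\frac{k}{p-1}+a+4(k-a)\frac{p+1}{p-1}\le\frac{4p+5}{p-1}\,k .
\]
For $p\ge23$ the right side is at most $97k/22$, which is at most $9k/2$.

For $p\le19$ we use the inequality of VandeBogert and Walker \cite{V}, and include a proof. We may take $X$ to be a simplicial complex. Let $\beta$ denote the total mod $p$ Betti number, so that $0<\beta(X/E)<\infty$. The group $C$ acts on $Y=X^p/E$ by cyclic permutation of the factors. Its fixed set consists of the classes of the points $(x,gx,\dots,g^{p-1}x)$ with $g\in E$, and so it is a disjoint union of $p^r$ copies of $X/E$. Smith's inequality and the Serre spectral sequence of $X^{p-1}\to Y\to X/E$ give
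\[
p^r\beta(X/E)\le\beta(Y)\le2^{k(p-1)}\beta(X/E).
\]
Thus $r\le k(p-1)/\log_2p$, and this is at most $9k/2$ when $p\le19$.
\end{proof}

In particular, if a finite group acts freely on a product of $k$ odd spheres, each of dimension less than $45$, then its rank at every prime is at most $9k/2$. For arbitrary odd dimensions, the two bounds in the proof show that its rank is at most $k\cdot\max\{9/2,\,(P-1)/\log_2P\}$, where $P$ is the largest prime factor of $\prod(n_j+1)$.

\begin{thebibliography}{99}

\bibitem{AB} A. Adem and W. Browder, The free rank of symmetry of $(S^n)^k$, \emph{Invent. Math.} 92 (1988), 431--440.

\bibitem{AD} A. Adem and J. F. Davis, Topics in transformation groups, in \emph{Handbook of Geometric Topology}, North-Holland, 2002, 1--54.

\bibitem{ACB} O. Antol\'in-Camarena and T. Barthel, A simple universal property of Thom ring spectra, \emph{J. Topol.} 12 (2019), 56--78.

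\bibitem{Bott} R. Bott, Vector fields and characteristic numbers, \emph{Michigan Math. J.} 14 (1967), 231--244.

\bibitem{Browder} W. Browder, Cohomology and group actions, \emph{Invent. Math.} 71 (1983), 599--607.

\bibitem{Carlsson} G. Carlsson, On the rank of abelian groups acting freely on $(S^n)^k$, \emph{Invent. Math.} 69 (1982), 393--400.

\bibitem{Davis} J. F. Davis, $S_3\times S_3$ acts freely on $S^3\times S^3$, arXiv preprint, 1998.

\bibitem{Hanke} B. Hanke, The stable free rank of symmetry of products of spheres, \emph{Invent. Math.} 178 (2009), 265--298.

\bibitem{Jacobson} N. Jacobson, \emph{Lie Algebras}, Interscience, 1962.

\bibitem{Lewis} G. Lewis, Free actions on $S^n\times S^n$, \emph{Trans. Amer. Math. Soc.} 132 (1968), 531--540.

\bibitem{Lurie} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Milnor} J. Milnor, Groups which act on $S^n$ without fixed points, \emph{Amer. J. Math.} 79 (1957), 623--630.

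\bibitem{NS} T. Nikolaus and P. Scholze, On topological cyclic homology, \emph{Acta Math.} 221 (2018), 203--409.

\bibitem{OY} O. B. Okutan and E. Yal\c{c}\i n, Free actions on products of spheres at high dimensions, \emph{Algebr. Geom. Topol.} 13 (2013), 2087--2099.

\bibitem{Olson} J. E. Olson, A combinatorial problem on finite abelian groups, I, \emph{J. Number Theory} 1 (1969), 8--10.

\bibitem{Smith} P. A. Smith, Permutable periodic transformations, \emph{Proc. Nat. Acad. Sci. U.S.A.} 30 (1944), 105--108.

\bibitem{V} K. VandeBogert, Carlsson's conjecture and the generalized total rank conjecture in characteristic two, arXiv:2607.22844, 2026.

\end{thebibliography}

\end{document}
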